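\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1 }\nopagebreak}

\title{Billiards in rectangles with arbitrary barriers}
\author{Claude}
\date{Autonomous unpublished manuscript}

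\begin{document}
\maketitle

\section{Introduction}

For $0<\xi,\alpha<1$, let $P(\xi,\alpha)$ be the billiard table obtained
by inserting the wall $\{\xi\}\times[0,\alpha]$ into the unit square.
Following Eskin, Masur and Schmoll \cite{EMS}, we count two kinds of
trajectories of length at most $T$. The function $N_c(\xi,\alpha,T)$
counts parallel families of closed trajectories, repetitions allowed.
For $i=1,2$, the function $N_s^{(i)}(\xi,\alpha,T)$ counts the
trajectories of multiplicity $i$ from the tip of the wall to itself that
bound no such family. As in \cite{EMS}, the counting is done on the
unfolded surface, which is described below.

\begin{theorem}\label{thm:billiard}
For all $\xi$ and $\alpha$, each of these three functions divided by
$T^2$ has a finite limit as $T\to\infty$. If $\xi$ is irrational, then
for every $\alpha$
\[
N_c\sim\frac14\cdot5\,\pi T^2,\qquad
N_s^{(1)}\sim\frac14\cdot\frac{27}{8}\,\pi T^2,\qquad
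N_s^{(2)}\sim\frac14\cdot\frac58\,\pi T^2 .
\]
\end{theorem}

The case of rational $\xi$ is known. It follows from Veech's theorem
\cite{Ve} when $\alpha$ is rational, and it is the main theorem of
\cite{EMS} when $\alpha$ is irrational. In that case the unfolded surface
covers a torus, and Ratner's theorem applies. Ratner's methods were later
extended to branched covers of lattice surfaces \cite{EMaMo}, to the
eigenforms of genus two \cite{Ba2,BSW}, and to some other loci of rank
one \cite{CWY}.

These results do not reach irrational $\xi$, for which the unfolded
surface has a dense orbit in its stratum. Neither does the almost
everywhere theorem of Eskin and Masur \cite{EMa}, since the tables form a
null set. What is known for an arbitrary surface is weaker. Masur
\cite{Ma1,Ma2} proved quadratic upper and lower bounds. Eskin, Mirzakhani
and Mohammadi \cite{EMM} obtained asymptotics after an extra average over
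$\log T$. Forni \cite{Fo2} replaced the average by the removal of a set
of values of $\log T$ of density zero (see also \cite{CK}), and he
conjectured that the underlying equidistribution needs no exceptional
set \cite[Conjecture 1.4]{Fo2}. We prove this for the surfaces of genus
two with dense orbit.

Let $\cH$ be the space of translation surfaces of area one in either of
the strata $\cH(2)$, $\cH(1,1)$, and let $\mu$ be its Masur--Veech
probability measure. For $x=(X,\omega)\in\cH$, let
$\Pi_x\subset H^1(X;\R)$ be the plane spanned by $\re\omega$ and
$\im\omega$. The surface $x$ is an {\em eigenform} if $\Pi_x$ is an
eigenspace of an endomorphism of $H^1(X;\Z)$ that is self-adjoint for the
intersection form. Torus covers are eigenforms. By McMullen \cite{Mc2},
every surface that is not an eigenform has a dense orbit under
$G=SL(2,\R)$. Put
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
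u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\]

\begin{theorem}\label{thm:equi}
Suppose $x\in\cH$ is not an eigenform. Then for every bounded interval
$J$ of positive length and every $\phi\in C_c(\cH)$,
\[
\lim_{t\to\infty}\frac1{|J|}\int_J\phi(a_tu_sx)\,ds
=\lim_{t\to\infty}\frac1{|J|}\int_J\phi(a_tr_\theta x)\,d\theta
=\int\phi\,d\mu .
\]
\end{theorem}

Together with the known results on eigenforms, this settles the existence
of quadratic asymptotics in genus two.

\begin{theorem}\label{thm:genus2}
On every translation surface of genus two, the number of saddle
connections and the number of cylinders of length at most $T$ are
asymptotic to constant multiples of $T^2$. Unless the surface is an
eigenform, the constants are those of a generic surface of the same area
in its stratum.
\end{theorem}

The table $P(\xi,\alpha)$ unfolds to a surface $S(\xi,\alpha)$ of area
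$4$ with two simple zeroes. It is obtained by slitting $\R^2/(2\Z)^2$
along $\{\pm\xi\}\times[-\alpha,\alpha]$ and gluing the two slits
crosswise. The function $N_c$ counts its cylinders. The function
$N_s^{(i)}$ counts its saddle connections between distinct zeroes, which
occur singly ($i=1$) or in pairs of equal holonomy ($i=2$). The numbers
$5$, $27/8$ and $5/8$ are the generic constants of $\cH(1,1)$, computed
in \cite{EMZ} and normalized as in \cite[\S3.3]{EMS}.

\head{Remark:} We show that limits of the arcs in Theorem~\ref{thm:equi}
have positive dimension transverse to the $G$-orbits, then that they have
full dimension, and we finish with the spectral gap. This plan comes from
homogeneous dynamics \cite{BFLM,LMW}. The cutting of boxes in
\S\ref{sec:full} is a version of the multislicing of B\'enard and He
\cite{BH}. In strata, a form of the last step is due to Sanchez
\cite{Sa}, and a closing lemma in $\cH(2)$ to Rached \cite{Ra}. The use
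of $\gamma+\gamma^{-1}$ in \S\ref{sec:positive} is McMullen's \cite{Mc1},
and Lemma~\ref{lem:growth} is in the spirit of \cite{BEW}. Our argument
gives no error term. It uses genus two in several places, and it leaves
the conjecture open in higher genus.

\section{Proof of Theorems \ref{thm:billiard}--\ref{thm:genus2}}

In this section we reduce the three theorems to a statement about
dimension, Theorem~\ref{thm:full}.

\subsection{Notation and known results}

Let $\cE\subset\cH$ be the set of eigenforms. Let $\cH^\circ$ be the open
invariant set of surfaces without nontrivial translation automorphisms.
It is a manifold, and its complement consists of torus covers.

Period coordinates identify $x=(X,\omega)$ with
$(\re\omega,\im\omega)\in\R^2\otimes H^1(X,\Sigma;\R)$, where $\Sigma$ is
the set of zeroes. Let $W_x$ be the complement of $\Pi_x$ for the
intersection form $\langle\cdot,\cdot\rangle$, and let $\widetilde W_x$
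be its preimage in relative cohomology. Put
\[
V_x=\R^2\otimes\widetilde W_x,\qquad \bar V_x=\R^2\otimes W_x ,
\]
and write their elements as pairs $v=(v_1,v_2)$. Then $\dim\bar V=4$. The
projection $v\mapsto\bar v$ has a kernel $\Rel$, of dimension $\rho=0$
for $\cH(2)$ and $\rho=2$ for $\cH(1,1)$. An element $g\in G$ maps $V_x$
to $V_{gx}$, acting as a matrix on the first factor and by parallel
transport on the second. This map has determinant one for the natural
volumes.

We give absolute cohomology and $\bar V$ the Hodge norm. We give $V$ the
continuous norm $\sup_\gamma|v(\gamma)|/|\omega(\gamma)|$ of \cite{AGY},
where $\gamma$ runs over saddle connections. On both $V$ and $\bar V$,
the map $g$ has norm at most $\|g\|^2$.

We use the following results, and also Bourgain's projection theorem,
which is stated in the Appendix.

\begin{itemize}
\item[(K1)] A probability measure on $\cH$ that is invariant under all
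$a_t$ and $u_s$ and vanishes on $\cE$ equals $\mu$. This combines
\cite[Theorem 1.4]{EMi} with the classification of $G$-invariant measures
in \cite{Mc2}.
\item[(K2)] There is a locally bounded $f_0:\cH\to[1,\infty)$ with
relatively compact sublevel sets, such that $f_0(gx)/f_0(x)$ is bounded
for bounded $g$, and
$\frac1{2\pi}\int_0^{2\pi}f_0(a_tr_\theta x)\,d\theta\le\frac12f_0(x)+C$
for all $x$ and all $t\ge t_0$ \cite[Proposition 2.13]{EMM}.
\item[(K3)] Parallel transport along $g$ changes the Hodge norm by a
factor of at most $\|g\|$. On $W$, transport along $a_t$ has norm strictly
less than $e^t$ for $t>0$ \cite[\S2]{Fo1}. The Lyapunov exponents of
$\mu$ on $W$ are $\pm\lambda$, where $\lambda=1/3$ for $\cH(2)$ and
$\lambda=1/2$ for $\cH(1,1)$ \cite{Ba1}.
\item[(K4)] The algebraic hull of the cocycle on relative cohomology is
the full group that respects the intersection form, the tautological
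plane and the kernel of the map to absolute cohomology
\cite[Theorem 1.2]{EFW}. Hence, up to $\mu$-null sets, the only measurable
$G$-invariant subbundles of $\widetilde W^*$ are $0$, $W^*$ and
$\widetilde W^*$.
\item[(K5)] The action of $G$ on $L^2(\mu)$ has a spectral gap
\cite{AGY}. So the matrix coefficients of a smooth vector of mean zero
decay like a negative power of $\|g\|$.
\end{itemize}

Fix a small compact neighborhood $\cB$ of $1$ in $G$. For $b\in\cB$ and
$s\in[0,1]$, the matrix $u_sb$ is a lower triangular matrix times some
$u_{s'}$. Hence for $t\ge0$,
\begin{equation}\label{eq:commute}
a_tu_sb=b'a_tu_{s'},\qquad \|b'-1\|\le C\|b-1\|,
\end{equation}
and $s\mapsto s'$ is within $C\|b-1\|$ of the identity in the $C^1$ norm.
In the same way, $a_tr_\theta=b'a_tu_{\tan\theta}$ for $|\theta|<\pi/2$,
where $b'$ is bounded, and tends to $1$ as $\theta\to0$, uniformly in
$t\ge0$.

\subsection{Limit measures and their dimension}

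Fix $x_*\in\cH\setminus\cE$. Let $\nu_t$ be the law of $a_tu_sx_*$ for
$s$ uniform in $[1/2,1]$, and let $\cL$ be the set of weak-$*$ limit
points of $\nu_t$ as $t\to\infty$. By (K2) and the last identity,
\begin{equation}\label{eq:tight}
\sup_{t\ge0}\int_0^2f_0(a_tu_sx_*)\,ds<\infty .
\end{equation}
So $\cL$ is a nonempty compact set of probability measures. It is mapped
to itself by every $a_t$, and each of its members is invariant under
every $u_s$. Lemma~\ref{lem:avoid} below shows that its members vanish on
$\cE$. Being compact, $\cL$ is therefore tight in $\cH^\circ$.

For $q\in\cH^\circ$ and small $v\in V_q$, let $q\oplus v$ be the surface
with periods $q+v$, rescaled to area one. The map
$(h,v)\mapsto h(q\oplus v)$, with $h\in G$ near $1$, is a chart around
$q$. These charts have two properties, uniformly on compact sets.
\begin{itemize}
\item[(C1)] Under a change of chart, the new $v$ is a smooth function of
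the old $v$, and the new $\bar v$ is a smooth function of the old
$\bar v$.
\item[(C2)] If $q$ and $gq$ lie in a compact set, and $v$ and $gv$ are
small enough in terms of that set, then
$g\,h(q\oplus v)=(ghg^{-1})(gq\oplus gv)$.
\end{itemize}
For (C1), note that $v$ determines the plane spanned by the real and
imaginary parts of the periods and is determined by it, and similarly for
$\bar v$ and absolute periods. For (C2), note that the paths
$g(q\oplus tv)$ and $gq\oplus t\,gv$ have the same starting point and the
same periods.

Fix a locally finite Borel partition of $\cH^\circ$, each piece of which
is relatively compact in such a chart with $\|h-1\|<1/100$. Every $x$ now
has coordinates $(p,h_x,v_x)$, where $p$ is the center of its chart and
labels its piece. Let $n$ be a large real parameter and let
$k\ge j\ge0$. The {\em cell} $[x]_{k,j}$ records $p$, the cube of side
$e^{-jn}$ containing $v_x$, and the cube of side $e^{-kn}$ containing
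$\bar v_x$. We also regard it as the set of surfaces with these data. The
{\em full cell} $[x]^+_{k,j}$ records in addition the cube of side
$e^{-jn}$ containing $\log h_x$.

Let $\Phi(k,j)$ be the supremum of the numbers $\gamma$ for which
\[
\lim_{n\to\infty}\ \sup_{\nu\in\cL}\
\nu\{x:\nu([x]_{k,j})>e^{-\gamma n}\}=0 .
\]

\begin{theorem}\label{thm:full}
$\Phi(1,1)=\dim V$.
\end{theorem}

The proof occupies \S\S\ref{sec:cocycle}--\ref{sec:full}.

\subsection{Equidistribution and counting}

\head{Proof of Theorem~\ref{thm:equi}.}
We show that $\cL=\{\mu\}$. Let $\phi\in C_c^\infty(\cH^\circ)$ and
$\eta>0$. Choose a compact $\cK\subset\cH^\circ$ with $\nu(\cK)>1-\eta$
for all $\nu\in\cL$. Put $\tau=n/3$ and
$F(x)=\int_0^1\phi(a_\tau u_sx)\,ds$. If $\nu\in\cL$ and
$\nu'=a_{-\tau}\nu$, then $\nu(\phi)=\nu'(F)$. With
$\phi_0=\phi-\mu(\phi)$, (K5) gives $\kappa>0$ such that
\[
\|F-\mu(\phi)\|_2^2=\int_0^1\!\!\int_0^1
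\bigl(\phi_0\circ u_{e^{2\tau}(s-s')},\phi_0\bigr)\,ds\,ds'
\le Ce^{-\kappa\tau}.
\]

There is $r>0$ such that, for large $n$ and $x\in\cK$, the function $F$
differs from $F(x)$ by at most $\eta$ on the set
\[
\{h(x\oplus v):\|h-1\|\le r,\ \|v\|\le e^{-n}\}.
\]
Indeed, the effect of $h$ is controlled by (\ref{eq:commute}). By (C2),
the points $a_\tau u_sx$ and $a_\tau u_s(x\oplus v)$ are within
$Ce^{2\tau-n}$ of each other whenever one of them is in the support of
$\phi$.

These sets have $\mu$-measure at least $C^{-1}e^{-n\dim V}$, and they
have bounded overlap if we take at most one $x$ from each cell
$[x]_{1,1}$. So at most $Ce^{n\dim V-\kappa\tau}$ cells contain a point
$x\in\cK$ with $|F(x)-\mu(\phi)|>2\eta$. By Theorem~\ref{thm:full}, the
$\nu'$-measure of their union tends to $0$. Hence
$|\nu(\phi)-\mu(\phi)|\le2\eta+2\eta\sup|\phi|$, and so $\nu=\mu$.

This proves the first limit for $J=[1/2,1]$ and every $x\notin\cE$.
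Replacing $x$ by $a_{t_0}u_{s_0}x$ gives every $J$. For the second limit,
cut $J$ into short arcs. The arc around $\theta_0$ stays uniformly close
to an expanding horocycle arc through $r_{\theta_0}x$, because
$a_tr_\theta=b'a_tu_{\tan\theta}$. \qed

\head{Proof of Theorem~\ref{thm:genus2}.}
For eigenforms the result is contained in \cite{Ve,EMS,Ba2,BSW}. For
$x\notin\cE$ we argue as in \cite[\S2]{EMS}. Let $f\in C_c(\R^2)$, and let
$\hat f(x)$ be the sum of $f$ over the holonomy vectors of the objects
being counted. By \cite[Proposition 3.2]{EMa} and the Siegel--Veech
formula, it is enough to show that the average of $\hat f(a_tr_\theta x)$
over $\theta$ tends to $\mu(\hat f)$.

The function $\hat f$ is continuous at each surface whose parallel saddle
connections stay parallel under all small deformations, hence
$\mu$-almost everywhere. Let $\ell$ be the length of the shortest saddle
connection. By \cite[Theorems 5.1, 5.2]{EMa}, $|\hat f|\le C\ell^{-5/4}$,
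and the averages of $\ell^{-3/2}$ over our circles are bounded. So
$\hat f$ is uniformly integrable on the circles, and
Theorem~\ref{thm:equi} applies. The argument covers all three counts of
Theorem~\ref{thm:billiard} as well. \qed

\head{Proof of Theorem~\ref{thm:billiard}.}
By \cite{Ve,EMS} we may assume that $\xi$ is irrational. The absolute
periods of $S(\xi,\alpha)$ are generated by $2\xi$, $2-2\xi$ and $2i$.
Suppose $\Pi$ is an eigenspace of an integral endomorphism. The class
$\im\omega$ is integral, so the eigenvalue is rational and $\Pi$ is
defined over $\mathbb Q$. Then the periods span a $\mathbb Q$-space of
dimension two, which is false. Hence $S(\xi,\alpha)$ is not an eigenform,
and it has the generic constants. The factor $1/4$ comes from its
area. \qed

\section{The cocycle}\label{sec:cocycle}

Throughout, $g_s=a_\tau u_s$, where $\tau\ge0$.

\subsection{Avoiding the eigenforms}

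For $v\in\bar V_x$ put
\[
\|v\|^2=\|v_1\|^2+\|v_2\|^2,\qquad
\Delta(v)=\langle v_1,v_2\rangle,\qquad
|v|_*^2=\|v\|^2-2\Delta(v).
\]
Then $\Delta$ is $G$-invariant and $0\le|v|_*^2\le2\|v\|^2$. Let
$\|g_s\|_x$ be the norm of $g_s:\bar V_x\to\bar V_{g_sx}$. It is at least
$e^\tau$.

\begin{lemma}\label{lem:moment}
There are an absolute constant $C_0$ and a function $C(x)$, bounded on
compact subsets of $\cH$, such that for all $\tau\ge0$ and nonzero
$v\in\bar V_x$,
\[
\int_0^1\left(\frac{|g_sv|_*}{\|g_s\|_x}\right)^{-1/8}ds
\le\min\bigl(C_0|v|_*^{-1/8},\ C(x)\|v\|^{-1/8}\bigr).
\]
\end{lemma}

\head{Proof.} See Appendix~A. \qed\medskip

Let $\cT_x$ be the set of non-scalar self-adjoint endomorphisms of
$H^1(X;\Z)$. For $T\in\cT_x$, let $v(T)\in\bar V_x$ be the pair of
$W$-components of $T\re\omega$ and $T\im\omega$. With respect to
$\Pi\oplus W$, the diagonal blocks of $T$ are scalars $t_1,t_2$, and the
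other two blocks are adjoint to each other. Hence
\begin{equation}\label{eq:Tnorm}
\|T\|\asymp|t_1|+|t_2|+\|v(T)\| .
\end{equation}
Along a $G$-orbit, $t_1$ and $t_2$ are constant and $v(T)$ is
equivariant. The surface $x$ is an eigenform exactly when $v(T)=0$ for
some $T\in\cT_x$.

\begin{lemma}\label{lem:avoid}
There are $K,C$ such that for all $R\ge1$ and $\nu\in\cL$,
\[
\nu\{x:\text{ some }T\in\cT_x\text{ has }\|T\|<R\text{ and }
\|v(T)\|<R^{-K}\}\le C/R .
\]
In particular $\nu(\cE)=0$.
\end{lemma}

\head{Proof.}
By iterating (K2), we can move any $x$ into a fixed compact set by some
$g$ with $\log\|g\|\le C\log f_0(x)+C$. By (K3), there is then $N_0\ge1$
such that at most $C(Rf_0(x))^{N_0}$ elements of $\cT_x$ have norm at most
$R$.

Consider the $G$-invariant family of those $T$ with $|t_1|,|t_2|\le R$
and $|\Delta(v(T))|\le1$. By (\ref{eq:Tnorm}), a member with
$|v(T)|_*\le1$ has $\|T\|\le C_1R$, where $C_1\ge1$ is absolute. Let
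$F(x)$ be the sum of $|v(T)|_*^{-1/8}$ over the members with
$\|T\|\le C_1R$.

Choose $\tau_0\ge1$ with $C_0e^{-\tau_0/8}\le1/2$, and let
$\tau\in[\tau_0,2\tau_0]$. Every term of $F(g_sx)$ comes from a member $T$
of norm at most $CR$ at $x$. By Lemma~\ref{lem:moment}, its integral over
$s\in[0,1]$ is at most $\frac12|v(T)|_*^{-1/8}$. This is either half of a
term of $F(x)$, or at most $1/2$. So
$\int_0^1F(g_sx)\,ds\le\frac12F(x)+C(Rf_0(x))^{N_0}$, and by concavity
\begin{equation}\label{eq:drift}
\int_0^1F(g_sx)^{1/N_0}\,ds\le2^{-1/N_0}F(x)^{1/N_0}+CRf_0(x).
\end{equation}
Since $x_*\notin\cE$, the second bound of Lemma~\ref{lem:moment} shows
that $\int_0^1F(g_sx_*)\,ds$ is finite, uniformly for $\tau$ in our range.

If $s_1,\dots,s_m$ are independent and uniform in $[0,1]$, then
$g_{s_m}\cdots g_{s_1}=a_{m\tau}u_s$. The density of $s$ is at most $1$,
is supported in $[0,2]$, and equals $1$ on $[1/2,1]$. Every large $t$ has
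the form $m\tau$. Iterating (\ref{eq:drift}) and using (\ref{eq:tight}),
we get $\limsup_t\nu_t(F^{1/N_0})\le CR$. The set in the lemma is open,
and on it $F\ge R^{K/8}/2$. So we may take $K=16N_0$. \qed

\subsection{Growth of covectors}

From now on we consider sequences of random objects, indexed by a
parameter that tends to infinity. The measure $\nu\in\cL$ may vary with
the parameter. {\em With high probability} means with probability tending
to $1$, and $o(1)$ denotes a quantity that tends to $0$ in probability.

All our conclusions are statements in probability. We may therefore
discard events of arbitrarily small probability, and assume that finitely
many random surfaces with tight laws lie in a compact subset of
$\cH^\circ$. Constants $C$, and the word ``bounded'', may depend on this
subset.

\begin{lemma}\label{lem:growth}
Let $q=bx_0$, where $x_0$ has law in $\cL$ and $b\in\cB$ is independent
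of $x_0$. Let $\psi\in V_q^*$ be a random unit covector, and let $s$ be
uniform in $[0,1]$ and independent of $(q,\psi)$. Then as $\tau\to\infty$,
\[
\|\psi\circ g_s^{-1}\|=e^{(1+\lambda+o(1))\tau}.
\]
Consequently $g_s^{-1}:V_{g_sq}\to V_q$ has norm
$e^{(1+\lambda+o(1))\tau}$, and transport on $W$ along $g_s$ has norm
$e^{(\lambda+o(1))\tau}$.
\end{lemma}

\head{Proof.}
Consider the law of $a_tu_s(q,[\psi])$ on the projective bundle
$\mathbb P(V^*)$, averaged over $t\in[0,\tau]$. By (\ref{eq:commute}), its
projection to $\cH^\circ$ is a mixture of measures $b'\nu'$, with $b'$ in
a compact set and $\nu'\in\cL$. Such mixtures form a compact set of
probability measures that vanish on $\cE$. Any limit $\hat\mu$ of the
averaged laws is invariant under $a_t$ and $u_s$, so it projects to $\mu$
by (K1).

The exponents on $\widetilde W^*$ are $\pm\lambda$ and, for $\cH(1,1)$,
also $0$. Those on $V^*$ are obtained by adding $\pm1$, so they are
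simple. Since $\hat\mu$ is $a_t$-invariant, forward and backward growth
rates agree $\hat\mu$-almost everywhere. Hence $\hat\mu$ is carried by the
graphs of the Oseledets lines. By the Mautner phenomenon, the indicator
function of each graph is $u_s$-invariant in $L^2(\hat\mu)$. So a line
whose graph has positive mass is $u_s$-equivariant. It has the form
$e\otimes F$, where $e$ is a coordinate axis and $F$ is an Oseledets line
of $\widetilde W^*$. Equivariance forces $e$ to be the expanding axis and
$F$ to be $u_s$-equivariant.

Suppose $F$ is not the top line. Then by Fubini's theorem it lies in the
subbundle
\[
\Bigl\{w\in\widetilde W^*:\ \limsup_{t\to\infty}\tfrac1t\log\|a_tu_sw\|\le0
\text{ for almost every }s\in\R\Bigr\}.
\]
This subbundle is $G$-invariant: for $g\in G$ and all but one $s$, we have
$a_tu_sg=b'a_tu_{s'}$, with $b'$ bounded in $t\ge0$ and $s'$ a M\"obius
function of $s$. It does not contain $W^*$, because $\lambda>0$. This
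contradicts (K4). So $\hat\mu$ is the lift of $\mu$ to the top line. In
particular it is ergodic for $a_t$.

Let $\chi$ be the logarithmic expansion of a covector under $a_1$. It is a
bounded continuous function on $\mathbb P(V^*)$, with
$\hat\mu(\chi)=1+\lambda$, and
\[
\log\|\psi\circ g_s^{-1}\|=\int_0^\tau\chi(a_tu_s(q,[\psi]))\,dt+O(1).
\]
Condition on any sequence of events with probabilities bounded below. A
limit of the conditional averaged laws is $a_t$-invariant and dominated by
a multiple of $\hat\mu$, so it equals $\hat\mu$. Thus the conditional mean
of $\tau^{-1}\log\|\psi\circ g_s^{-1}\|$ tends to $1+\lambda$. Applying
this to the events of deviation above and below $1+\lambda$ proves the
first claim. For the others, let $\psi$ run over a basis of $V_q^*$ or of
$\bar V_q^*$. \qed\medskip

Fix $\lambda'\in(\lambda,1)$, and put $\kappa_0=1-\lambda'$.

\begin{corollary}\label{cor:dio}
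There is $K'\ge1$ such that, as $R\to\infty$, a random surface $y$ with
law in $\cL$ has the following property with high probability:
\begin{itemize}
\item[$(D_R)$] for every $T\in\cT_y$ with $\|T\|\le R$, the distance from
$T\im\omega$ to $\Pi_y$ is at least $R^{-K'}$.
\end{itemize}
\end{corollary}

\head{Proof.}
Put $t=(2K+2)\kappa_0^{-1}\log R$ and $x=a_{-t}y$. The law of $x$ is in
$\cL$ and is $u_s$-invariant. So by Lemma~\ref{lem:growth}, with high
probability transport on $W$ between $x$ and $y$ has norm at most
$e^{\lambda't}$. If $T$ violates $(D_R)$ at $y$, then at $x$ we have
\[
\|v(T)\|\le Re^{-\kappa_0t}+e^{2t}R^{-K'}<R^{-2K},
\]
provided $K'$ is large. Also $\|T\|<R^2$ at $x$, by (\ref{eq:Tnorm}). Now
apply Lemma~\ref{lem:avoid} with $R^2$ in place of $R$. \qed

\section{Positive dimension}\label{sec:positive}

\subsection{Information}

The parameter is now $n\to\infty$. For real random variables, write
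$U\lesssim U'$ if for every $\eps>0$ we have $U\le U'+\eps$ with high
probability. Write $U\approx U'$ if both inequalities hold.

Let $Z$ be a discrete random variable and $Y$ any random variable. Let
$I(Z|Y)$ be $-1/n$ times the logarithm of the conditional probability,
given $Y$, of the value that $Z$ takes. We do not take its expectation, so
it is a nonnegative random variable. It obeys three rules.
\begin{itemize}
\item[(I1)] $I(Z,Z'|Y)=I(Z|Y)+I(Z'|Z,Y)$.
\item[(I2)] $I(Z|Y,Y')\lesssim I(Z|Y)$.
\item[(I3)] If each value of $Y$ leaves at most $Ce^{\gamma n}$
possibilities for $Z$, then $I(Z|Y)\lesssim\gamma$.
\end{itemize}
Rule (I2) is Markov's inequality, since $e^{n(I(Z|Y,Y')-I(Z|Y))}$ has mean
at most $1$. In (I3), the possibilities of conditional probability below
$e^{-(\gamma+\eps)n}$ have total probability at most $Ce^{-\eps n}$. This
proof allows us to discard an event of small probability first. By (I1)
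and (I3), two variables that determine each other up to boundedly many
possibilities have the same information, up to $\approx$. In particular,
recording whether an event has occurred changes nothing.

For a random surface $x$, put $i_x(k,j)=I([x]_{k,j})$. Then $\Phi(k,j)$ is
the largest constant such that $i_x(k,j)\gtrsim\Phi(k,j)$ for every
sequence of random surfaces with laws in $\cL$. The function $\Phi$ is
homogeneous of degree one. By (I3), for $k'\ge k$ and $j'\ge j$,
\begin{equation}\label{eq:lip}
0\le\Phi(k',j')-\Phi(k,j)\le4(k'-k)+\rho(j'-j).
\end{equation}
If $x$ has tight laws and $b$ is a random element of a compact subset of
$G$, then by (C1) and (C2) the cells of $x$ and $bx$ determine each other
up to boundedly many possibilities. Hence
\begin{equation}\label{eq:inv}
i_{bx}(k,j)\approx i_x(k,j).
\end{equation}

\subsection{A closing argument}

\begin{proposition}\label{prop:positive}
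$\Phi(1,0)>0$.
\end{proposition}

\head{Proof.}
Fix $\eps>0$ with $(9K'+8)\eps<\kappa_0/3$. Put $\tau=n/(3K'+3)$ and
$\delta=e^{2\tau-n}=e^{-(3K'+1)\tau}$. Let $\nu\in\cL$, let $x$ have law
$a_{-\tau}\nu$, and put $y_s=g_sx$, which has law $\nu$. Call $s\in[0,1]$
{\em good} for $x$ if
\begin{itemize}
\item $y_s$ lies in a fixed large compact set;
\item transport on $W$ from $x$ to $y_s$ has norm at most
$e^{\lambda'\tau}$;
\item $y_s$ satisfies $(D_R)$ for $R=e^{3\tau}$ and for $R=e^{9\eps\tau}$.
\end{itemize}
By Lemma~\ref{lem:growth} and Corollary~\ref{cor:dio}, a uniform $s$ is
good with probability as close to $1$ as we wish.

We claim that for large $n$, the set $S$ of good $s$ for which $y_s$ lies
in a given cell $[\,\cdot\,]_{1,0}$ has measure less than
$e^{-\eps\tau}$. This suffices. Given $x$, at most $e^{\eps\tau/2}$ cells
have conditional probability $e^{-\eps\tau/2}$ or more, and by the claim
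the good $s$ that land in them have measure at most $e^{-\eps\tau/2}$. So
$I([y_s]_{1,0}|x)\gtrsim\eps/(6K'+6)$, and (I2) finishes the proof.

Let $s,s'\in S$. Put $y=y_s$ and $y'=y_{s'}=u_ry$, where
$r=e^{2\tau}(s'-s)$, and put $h=h_{y'}h_y^{-1}$. Transport along the
horocycle from $y$ to $y'$, and then back inside the chart, defines a
symplectic automorphism $\gamma$ of the integral cohomology of $y$, with
$\|\gamma\|\le C(1+|r|)$. In the chart, the absolute periods of $y'$ are
those of $hy$ up to $O(e^{-n})$. Therefore
\begin{equation}\label{eq:gamma}
\begin{pmatrix}\gamma\re\omega\\ \gamma\im\omega\end{pmatrix}
=m\begin{pmatrix}\re\omega\\ \im\omega\end{pmatrix}+O(\delta),
\qquad m=u_{-r}h .
\end{equation}
Also $\gamma$ maps $W_y$ to $W_{y'}$, which makes an angle $O(e^{-n})$
with $W_y$. It does so with norm $O(e^{2\lambda'\tau})$, as we see by
transporting through $x$. So $\gamma$ is block diagonal for
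$\Pi_y\oplus W_y$, up to $O(\delta)$.

The integral endomorphism $T=\gamma+\gamma^{-1}$ is self-adjoint, since
$\gamma^{-1}$ is the adjoint of $\gamma$. Up to $O(\delta)$, it acts on
the two planes as multiplication by the traces of the two blocks. By
$(D_R)$ with $R=e^{3\tau}$, it is a scalar $t\in\Z$. Comparing traces
gives
\begin{equation}\label{eq:trace}
\tr m=\tr h-rh_{21}=t+O(\delta),\qquad |t|\le Ce^{2\lambda'\tau}.
\end{equation}

Suppose that $|S|\ge e^{-\eps\tau}$. By the pigeonhole principle, $S$
contains $s'$ and $s''$ with
$1\le e^{2\tau}(s''-s')\le e^{2\eps\tau}$. It also contains a point $s$ at
distance at least $e^{-\eps\tau}/4$ from both. By (\ref{eq:trace}), the
pairs $(s,s')$ and $(s,s'')$ have $|h_{21}|\le e^{-\kappa_0\tau}$.
Multiplying matrices, the pair $(s',s'')$ has
$|h_{21}|\le Ce^{-\kappa_0\tau}$. From now on $y,r,h,m,\gamma,t$ refer to
this last pair.

Now $rh_{21}\to0$ and $h$ is within $1/10$ of the identity, so
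(\ref{eq:trace}) gives $t=2$. Thus $N=\gamma-1$ satisfies $N^2=0$, and its
rank is at most $2$. The trace and determinant of $m-1$ are $O(\delta)$,
while $m_{21}=h_{21}$ and $1/2\le|m_{12}|\le Ce^{2\eps\tau}$. Hence
\[
(m_{11}-1)^2=-m_{12}m_{21}+O(\delta),\qquad\text{so}\qquad
|m_{11}-1|\le e^{-\kappa_0\tau/3}.
\]
By the first row of (\ref{eq:gamma}), $\im\omega$ is within
$Ce^{-\kappa_0\tau/3}$ of the image of $N$.

Since $\|N\|\le Ce^{2\eps\tau}$, Cramer's rule gives independent integral
classes $c_1,c_2$ of norm at most $Ce^{4\eps\tau}$ that are symplectically
orthogonal to this image. The endomorphism
\[
T'=\langle\cdot,c_1\rangle c_2-\langle\cdot,c_2\rangle c_1
\]
is integral and self-adjoint. It has rank two, and $T'N=0$. So
$T'\in\cT_y$, with $\|T'\|\le Ce^{8\eps\tau}$ and
$\|T'\im\omega\|\le Ce^{(8\eps-\kappa_0/3)\tau}$. This contradicts $(D_R)$
for $R=e^{9\eps\tau}$, and proves the claim. \qed

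\section{Full dimension}\label{sec:full}

\subsection{Passing to a linear problem}

Fix $k\ge j>0$ and $0<c\le j/10$. Put $\tau=cn$, $k_0=k-3c$ and
$j_0=j-3c$. Take any sequence $\nu\in\cL$. Let $x_0$, $b$, $s$ be
independent, with $x_0$ of law $a_{-\tau}\nu$, with $b$ uniform in $\cB$
for Haar measure, and with $s$ uniform in $[0,1]$. Put
\[
x=bx_0,\qquad g=g_s,\qquad y=gx .
\]
By (\ref{eq:inv}), $i_x\gtrsim\Phi$ at every pair of scales. By
(\ref{eq:commute}), $y$ is a bounded translate of a surface of law $\nu$.
So a constant lower bound for $i_y(k,j)$ that holds for all sequences
$\nu$ is a lower bound for $\Phi(k,j)$.

Let $Q=[x]^+_{k_0,j_0}$. Choose $q$ according to the conditional law of
$x$ given $Q$, independently of everything else given $Q$. Then $(q,s)$
has the law of $(x,s)$, so Lemma~\ref{lem:growth} applies at $q$. Write
\[
B(k',j')=B_q(k',j')=\{w\in V_q:\|w\|\le e^{-j'n},\ \|\bar w\|\le e^{-k'n}\}.
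\]
By (C1), $x=h(q\oplus v)$ with $\|h-1\|\le Ce^{-j_0n}$ and
$v\in CB(k_0,j_0)$. Let $\theta$ be the conditional law of $v$ given $q$.

By a {\em body} we mean a symmetric convex body $\Omega\subset V_q$. It
may depend on $q$, on $s$, and on independent copies of $s$. Define
\[
I(\Omega)=i_x(k_0,j_0)-\tfrac1n\log\theta(v+\Omega),\qquad
D(\Omega)=-\tfrac1n\log\vol\Omega-I(\Omega).
\]
Tile $V_q$ by translates of a parallelepiped comparable to $\Omega$, and
call the one containing $v$ its {\em $\Omega$-tile}. Up to $\approx$, we
may replace $v+\Omega$ by this tile in the definition. The reason is that
$\theta(v+C\Omega)/\theta(\text{tile of }v)$ has bounded mean, for any
fixed $C$ and any such tiling. The body that matters is
\[
E=g^{-1}B_{gq}(k,j),\qquad \vol E\asymp e^{-(4k+\rho j)n}.
\]

\begin{lemma}\label{lem:linear}
We have $I(B(k',j'))\approx i_x(k',j')$ whenever $k'\ge k_0$ and
$k'\ge j'\ge j_0$. Moreover $i_y(k,j)\gtrsim I(E)$.
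\end{lemma}

\head{Proof.}
Let $z=(p,v_x)$ be the transverse coordinates of $x$. Given $x_0$, the
variable $z$ takes boundedly many values and $h_x$ has bounded density.
Conditioning on $x_0$ by (I2), we obtain:
\begin{itemize}
\item[$(*)$] if, given $z$ and $g$, each value of $Z$ confines $h_x$ to a
set of Haar measure at most $Ce^{-\gamma n}$, then
$I(Z|z,g)\gtrsim\gamma$.
\end{itemize}
Together with (I2) and (I3), this gives
\[
I(Q|z,g)\approx3j_0,\qquad I(Q)\approx i_x(k_0,j_0)+3j_0,\qquad
I(Q,[x]_{k',j'})\approx i_x(k',j')+3j_0 .
\]
By (C1), given $q$, the cell $[x]_{k',j'}$ and the $B(k',j')$-tile of $v$
determine each other up to boundedly many possibilities. Also
\[
I([x]_{k',j'}|q)=I([x]_{k',j'}|Q)\approx i_x(k',j')-i_x(k_0,j_0).
\]
This proves the first claim.

Let $Q'=[y]^+_{k,j}$. By (I3) and (I2), $i_y(k,j)+3j\gtrsim I(Q'|g)$. The
map $g^{-1}$ enlarges displacements in $G$, $V$ and $\bar V$ by at most
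$Ce^{2\tau}$. So by (C2), $Q'$ and $g$ leave boundedly many possibilities
for $Q$, and
\[
I(Q'|g)\approx I(Q)+I(Q'|Q,g)=I(Q)+I(Q'|q,g).
\]
By (C2) again, $y=(ghg^{-1})(gq\oplus gv)$, where $ghg^{-1}-1$ and $gv$
are exponentially small. So, given $q$ and $g$, the cell $Q'$ leaves
boundedly many possibilities for the $E$-tile of $v$. This tile is a
function of $(z,q,g)$. By (I1) and (I2),
\[
I(Q'|q,g)\gtrsim I(E)-i_x(k_0,j_0)+I(Q'|z,q,g).
\]
Finally, $I(Q'|z,q,g)=I(Q',Q|z,g)-I(Q|z,g)$. Two points with the same
$z,g,Q,Q'$ differ by some $h'\in G$ near $1$ with
$\|gh'g^{-1}-1\|\le Ce^{-jn}$. Conjugation preserves Haar measure, so
$(*)$ gives $I(Q',Q|z,g)\gtrsim3j$. Adding these estimates proves the
second claim. \qed

\subsection{Slicing}

Write $\Omega\prec\Omega'$ if, for every $\eps>0$, we have
$\Omega\subset e^{\eps n}\Omega'$ with high probability. We need three
facts.
\begin{itemize}
\item[(B1)] If $\Omega\prec\Omega'$, then $I(\Omega')\lesssim I(\Omega)$
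and $D(\Omega')\lesssim D(\Omega)$.
\item[(B2)] $I(\Omega\cap\Omega')+I(\Omega+\Omega')\lesssim
I(\Omega)+I(\Omega')$, and the reverse inequality holds for $D$.
\item[(B3)] Let $U(s)$ depend on $(x,q,s)$ and let $U'$ depend on $(x,q)$.
If $\sum_{i=1}^mU(s_i)\gtrsim U'$ for independent copies $s_i$ of $s$,
then $U(s)\gtrsim U'/m$.
\end{itemize}
Fact (B1) follows from (I3) by counting tiles. For (B2), note that up to
boundedly many possibilities the tiles of $\Omega$ and $\Omega'$ together
determine that of $\Omega\cap\Omega'$, and each alone determines that of
$\Omega+\Omega'$. Now use (I1) and (I2). The statement for $D$ follows
because
$\vol(\Omega\cap\Omega')\vol(\Omega+\Omega')\asymp\vol\Omega\,\vol\Omega'$,
as one sees by replacing the bodies with ellipsoids and diagonalizing. For
(B3), if $U(s)<U'/m-\eps$ has probability $\eta$, then by Jensen's
inequality it holds for all the $s_i$ at once with probability at least
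$\eta^m$.

Let $E_1,E_2,\dots$ be the copies of $E$ defined by independent
$s_1,s_2,\dots$.

\begin{lemma}\label{lem:slice}
Let $Z\subset Y$ be bodies that depend only on $q$. Suppose that
$Y\prec Z+\sum_{i=1}^m(E_i\cap Y)$. Then
\[
D(E\cap Y)\lesssim D(E\cap Z)-\tfrac1m\bigl(D(Z)-D(Y)\bigr).
\]
\end{lemma}

\head{Proof.}
Put $\Omega_i=Z+(E_i\cap Y)$. All these bodies contain $Z$, so (B2) and
(B1) give
\[
D(\Omega_1+\dots+\Omega_i)+D(\Omega_{i+1})
\lesssim D(\Omega_1+\dots+\Omega_{i+1})+D(Z).
\]
Summing over $i$, we get $\sum D(\Omega_i)\lesssim(m-1)D(Z)+D(Y)$. By
(B3), applied to $-D$,
\[
D(Z+(E\cap Y))\lesssim D(Z)-\tfrac1m\bigl(D(Z)-D(Y)\bigr).
\]
Now apply (B2) to $Z$ and $E\cap Y$. \qed\medskip

To verify the hypothesis we use two spanning properties.
\begin{itemize}
\item[(S1)] The preimage under $g$ of the unit ball of $V_{gq}$ is $\prec$
the ball of radius $e^{(1+\lambda)\tau}$, and this ball is $\prec$ the sum
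of $\dim V$ independent copies of the preimage. The same holds in $\bar V$
with four copies.
\item[(S2)] Let $\Lambda_s=\{w\in V_q:w_1+sw_2=0\}$. Every $Y=B(k',j')$
satisfies $Y\prec(Y\cap\Lambda_{s_1})+(Y\cap\Lambda_{s_2})$.
\end{itemize}
To prove (S1), choose vectors in the successive copies one at a time. At
each step, apply Lemma~\ref{lem:growth} to a unit covector that kills the
vectors already chosen. It yields a vector on which this covector has size
$e^{(1+\lambda+o(1))\tau}$, and whose norm is of the same size. Property
(S2) holds because $|s_1-s_2|=e^{-o(1)n}$.

We also need bounds for $g$. Split $\widetilde W_q$ as the sum of the
kernel and a copy of $W_q$. Since $g$ acts on $\Rel$ as it does on $\R^2$,
we get
\begin{equation}\label{eq:bound1}
\|gw\|\le Ce^{\tau}\|w\|+Ce^{2\tau}\|\bar w\| .
\end{equation}
For $w\in\Lambda_s$ we have $gw=(0,e^{-\tau}w_2)$, and so
\begin{equation}\label{eq:bound2}
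\|gw\|\le Ce^{-\tau}\|w\|+Ce^{2\tau}\|\bar w\|,\qquad
\|g\bar w\|\le e^{-(1-\lambda+o(1))\tau}\|\bar w\| .
\end{equation}

\subsection{The absolute directions}

The following is Bourgain's projection theorem, restated for measures.

\begin{lemma}\label{lem:proj}
Given $0<\beta<4$, there is $\eps>0$ such that the following holds for
small $\delta>0$. Let $w$ be a random point of the unit ball of $\R^4$,
with law $\vartheta$. Let $\psi$ be an independent random unit covector
with $\Pr(|\psi(e)|\le r)\le\delta^{-\eps}r^{1/8}$ for all unit vectors
$e$ and all $r\ge\delta$. Let $A$ be the set of points $w$ such that
\[
\vartheta(\Ball(w,\delta))\ge\delta^{\beta+\eps},\qquad
\vartheta(\Ball(w,r))\le\delta^{-\eps}r^\beta\ \text{ for all }r\ge\delta .
\]
Then the probability that $w\in A$ and
$\vartheta\{w':|\psi(w'-w)|\le\delta\}\ge\delta^{\beta/4+\eps}$ is at most
$2\delta^\eps$.
\end{lemma}

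\head{Proof.} See Appendix~A. \qed

\begin{proposition}\label{prop:touch}
Let $k>j>0$. There is no smooth function $\Xi$ near $(k,j)$ with
$\Xi\le\Phi$, with $\Xi(k,j)=\Phi(k,j)$, and with
$0<\partial_k\Xi(k,j)<4$.
\end{proposition}

\head{Proof.}
Suppose $\Xi$ exists. Let $L$ be its affine approximation at $(k,j)$. Let
$\beta=\partial_k\Xi(k,j)$, and let $\eps$ be given by
Lemma~\ref{lem:proj}; we may assume $\eps<1/2$. Take $c<(k-j)/10$, to be
reduced below. Put
\begin{gather*}
k_1=k-(1+\lambda)c,\qquad k_2=k-(1-\lambda)c,\\
k_3=k+(1-\lambda)c,\qquad k_4=k+(1+\lambda)c,\\
j_1=j_2=j-c,\qquad j_3=j_4=j+c,
\end{gather*}
and $B_i=B(k_i,j_i)$. These bodies decrease with $i$, and the four pairs
$(k_i,j_i)$ have average $(k,j)$. Our choice of $c$ ensures that on $B_1$
the terms $e^{2\tau}\|\bar w\|$ in (\ref{eq:bound1}) and
(\ref{eq:bound2}) are at most $e^{-jn}$.

\head{Step 1: cutting the body $E$.}
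Consider the vectors $w$ in the chosen copy of $\bar V_q$ with
$\|g\bar w\|\le e^{-kn}$. By (S1) and (\ref{eq:bound1}), they form a set
$\prec E\cap B_1$. Also $B_2$ contains $B_1\cap\Rel$. So by (S1),
Lemma~\ref{lem:slice} applies to $B_2\subset B_1$ with $m=4$.

By (\ref{eq:bound2}), $B_2\cap\Lambda_s\prec E$. So by (S2), the lemma
applies to $B_3\subset B_2$ with $m=2$.

The singular values of $g$ on $\bar V_q$ are
$e^{(\pm1\pm\lambda+o(1))\tau}$. Let $\psi_s$ be the unit covector that
belongs to the largest one, and put
\[
\Omega=\{w\in B_3:|\psi_s(\bar w)|\le e^{-k_4n}\},\qquad
\Gamma=I(\Omega)-\tfrac34I(B_3)-\tfrac14I(B_4).
\]
Then $\Omega\prec E\cap B_3$, by (\ref{eq:bound1}) and the sizes of the
two largest singular values. Also
$\vol\Omega\asymp(\vol B_3)^{3/4}(\vol B_4)^{1/4}$. Writing $D_i=D(B_i)$
and using $D(E)\lesssim D(E\cap B_1)$, we obtain
\[
D(E)\lesssim\tfrac34D_3+\tfrac14D_4-\Gamma
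-\tfrac12(D_3-D_2)-\tfrac14(D_2-D_1)=\tfrac14\sum_{i=1}^4D_i-\Gamma .
\]
The volume terms on the two sides agree. So Lemma~\ref{lem:linear} gives
\begin{equation}\label{eq:multi}
i_y(k,j)\gtrsim\tfrac14\sum_{i=1}^4i_x(k_i,j_i)+\Gamma .
\end{equation}

\head{Step 2: $\Gamma\gtrsim0$.}
Put $\delta=e^{-(k_4-k_3)n}=e^{-2\lambda\tau}$. Let $S_q$ be the set of
$s$ for which the second singular value is at most $\delta^{1-\eps}$ times
the first. With high probability, $s\in S_q$ and $|S_q|\ge1/2$. For
$s\in S_q$ and a unit vector $e\in\bar V_q$, we have
$\|ge\|/\|g\|_q\le|\psi_s(e)|+\delta^{1-\eps}$. By
Lemma~\ref{lem:moment} and Markov's inequality,
\begin{equation}\label{eq:nonconc}
|\{s\in S_q:|\psi_s(e)|\le r\}|\le C(r+\delta^{1-\eps})^{1/8}.
\end{equation}
Apply this successively, with $e$ killed by the covectors already chosen.
It shows that four independent copies of $\psi_s$ have determinant
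$e^{-o(1)n}$ in absolute value. So the corresponding copies of $\Omega$
satisfy $\Omega_1\cap\dots\cap\Omega_4\prec B_4$. They all lie in $B_3$.
Three applications of (B2), together with (B1), give
$\sum I(\Omega_i)\gtrsim3I(B_3)+I(B_4)$. By (B3), $\Gamma\gtrsim0$.

\head{Step 3: a strict gain.}
Put $\eps_1=\lambda\eps/2$ and $\sigma=i_x-L$. We have
$i_x\gtrsim\Phi\ge\Xi$, and $\Xi\ge L-O(c^2)$ at the scales in use. So we
can fix $c$ so small that
\begin{equation}\label{eq:excess}
\sigma\gtrsim-\eps_1c/10
\end{equation}
at each of the pairs $(k_i,j_i)$, and at $(k',j_3)$ for each
$k'\in[k_3,k_4]$. Let $\mathcal G$ be the event that $\sigma(k_3,j_3)$ and
$\sigma(k_4,j_4)$ are both at most $\eps_1c$. Off $\mathcal G$,
(\ref{eq:multi}), (\ref{eq:excess}) and Step 2 give
\begin{equation}\label{eq:gain}
i_y(k,j)\gtrsim L(k,j)+\eps_1c/10 .
\end{equation}

We prove the same bound on $\mathcal G$. Let $\vartheta$ be the
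conditional law of $\bar v$, given $q$ and the $B_3$-tile of $v$.
Translate it, and dilate it by $C^{-1}e^{k_3n}$, so that it lies in the
unit ball. Let $w$ be the image of $\bar v$. By Lemma~\ref{lem:linear},
for $0\le t\le1$,
\[
-\tfrac1n\log\vartheta(\Ball(w,\delta^t))
\approx2\lambda c\beta t+\sigma(k_3+2\lambda ct,j_3)-\sigma(k_3,j_3).
\]
On $\mathcal G$, the right side is
$\gtrsim2\lambda c\beta t-1.1\eps_1c$. For $t=1$ it is also
$\lesssim2\lambda c\beta+1.1\eps_1c$. Note that
$\delta^\eps=e^{-4\eps_1cn}$. By monotonicity it is enough to check
finitely many $t$, so on $\mathcal G$ the point $w$ lies in the set $A$ of
Lemma~\ref{lem:proj} with high probability.

Given $q$, the covector $\psi_s$ is independent of $v$. Conditioned on
$s\in S_q$, it satisfies the hypothesis of that lemma, by
(\ref{eq:nonconc}). Hence on $\mathcal G$,
\[
I(\Omega)-I(B_3)\gtrsim\tfrac12\lambda c\beta+4\eps_1c,\qquad
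\tfrac14\bigl(I(B_4)-I(B_3)\bigr)\lesssim\tfrac12\lambda c\beta+\eps_1c .
\]
So $\Gamma\gtrsim3\eps_1c$ on $\mathcal G$, and (\ref{eq:gain}) follows
there from (\ref{eq:multi}) and (\ref{eq:excess}).

The constant in (\ref{eq:gain}) does not depend on the sequence $\nu$.
Therefore $\Phi(k,j)>L(k,j)=\Phi(k,j)$, a contradiction. \qed

\begin{corollary}\label{cor:linear}
There is $\zeta\ge0$ such that $\Phi(k,j)=4k+(\rho-\zeta)j$ for all
$k\ge j>0$.
\end{corollary}

\head{Proof.}
By homogeneity and (\ref{eq:lip}), it is enough to rule out that
$\Phi(k',1)-\Phi(1,1)<4(k'-1)$ for some $k'>1$. Suppose this happens.
Choose a smooth $\chi$ on $[1,\infty)$ with $0<\chi'<4$, with
\[
\chi(k')-\chi(1)>\Phi(k',1)-\Phi(1,1),
\]
and with $\chi'<\Phi(1,0)/2$ near infinity. This is possible by
Proposition~\ref{prop:positive}. Since $\Phi(k,1)\ge k\Phi(1,0)$, the
continuous function $\Phi(k,1)-\chi(k)$ tends to infinity. It is smaller
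at $k'$ than at $1$, so it attains its minimum at some $k^*>1$. Add a
constant to $\chi$ so that the minimum is $0$. Then
$\Xi(k,j)=j\chi(k/j)$ contradicts Proposition~\ref{prop:touch} at
$(k^*,1)$. \qed

\subsection{The relative direction}

\head{Proof of Theorem~\ref{thm:full}.}
We must show that $\zeta=0$. For $\cH(2)$ this is immediate, because
$\Phi(k,j)$ does not depend on $j$ by (\ref{eq:lip}).

For $\cH(1,1)$, take $k=j=1$ and $c=1/10$. Put $k_1=1-(1+\lambda)c$ and
\[
Z_1=B(1+2c,1+c)\ \subset\ Z_2=B(1+2c,1-c)\ \subset\ Z_3=B(k_1,k_1).
\]
By (\ref{eq:bound1}), $Z_1\prec E$, so $D(E\cap Z_1)\lesssim D(Z_1)$. By
(\ref{eq:bound2}), $Z_2\cap\Lambda_s\prec E$, so Lemma~\ref{lem:slice}
applies to $Z_1\subset Z_2$ with $m=2$. By (S1) for the whole space $V$,
it applies to $Z_2\subset Z_3$ with $m=6$. Hence
\begin{align*}
D(E)&\lesssim D(Z_1)-\tfrac12\bigl(D(Z_1)-D(Z_2)\bigr)
-\tfrac16\bigl(D(Z_2)-D(Z_3)\bigr)\\
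&=\tfrac12D(Z_1)+\tfrac13D(Z_2)+\tfrac16D(Z_3).
\end{align*}
By Lemma~\ref{lem:linear} and Corollary~\ref{cor:linear}, we have
$D(B(k',j'))\lesssim\zeta j'$, and also $6-i_y(1,1)\lesssim D(E)$.
Therefore
\[
6-i_y(1,1)\lesssim
\zeta\left(\frac{1+c}2+\frac{1-c}3+\frac{1-(1+\lambda)c}6\right)
=\zeta\left(1-\frac{\lambda c}6\right).
\]
This holds for every sequence $\nu$, so
$\zeta=6-\Phi(1,1)\le\zeta(1-\lambda c/6)$. Thus $\zeta=0$. \qed

\appendix
\section{Appendix: Two estimates}

\head{Proof of Lemma~\ref{lem:moment}.}
Put $y=e^{-2\tau}$ and $z=s+iy$. The surface $g_sx$ carries the
holomorphic form $\re\omega+z\im\omega$. As $z$ ranges over the upper half
plane $\HH$, these Riemann surfaces form a holomorphic family. Choose an
orthonormal basis $w_1,w_2$ of $W_x$ such that $w_1+iw_2$ is holomorphic
at $x$. The holomorphic line in $W\otimes\mathbb C$ at $z$ is then spanned
by $\eta_z=w_1+f(z)w_2$, where $f:\HH\to\HH$ is holomorphic and $f(i)=i$.
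The Hodge norm at $z$ is given by
\[
\|\alpha w_1+\beta w_2\|_z^2=|\alpha f(z)-\beta|^2/\im f(z).
\]
In particular $\|g_s\|_x^2\le3(1+|f|^2)/(y\im f)\le3|f+i|^2/(y\im f)$.

Write $v_l=\alpha_lw_1+\beta_lw_2$ for $l=1,2$. Put
$p_1=\alpha_1+\alpha_2z$ and $p_2=\beta_1+\beta_2z$, and
\[
P(z)=\langle v_1+zv_2,\eta_z\rangle=p_1(z)f(z)-p_2(z).
\]
Direct computation gives $|P(i)|=|v|_*$. The same computation at $g_sx$
gives $|g_sv|_*=|P(z)|/\sqrt{y\im f(z)}$. So
$|g_sv|_*/\|g_s\|_x\ge|F(z)|/\sqrt3$, where $F=P/(f+i)$. Let $\mathcal D$
be the disc $|z-i|\le1/2$. We claim that
\begin{equation}\label{eq:claim}
\int_0^1|F(s+iy)|^{-1/8}\,ds\le C\bigl(\max_{\mathcal D}|F|\bigr)^{-1/8}
\end{equation}
for every holomorphic $f:\HH\to\HH$, with $C$ absolute.

This implies the lemma. The first bound holds because $|F(i)|=|v|_*/2$.
If $P$ vanished identically, then $f=p_2/p_1$ would be an automorphism of
$\HH$, and transport on $W$ along $a_t$ would have norm $e^t$, contrary to
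(K3). So $\max_{\mathcal D}|F|>0$, and the second bound follows by
continuity and compactness.

To prove the claim, call a holomorphic function on $\HH$ {\em elementary}
if it is a nonzero polynomial of degree at most one, or if it has no
zeroes and takes values in a closed half plane whose boundary passes
through $0$. For elementary $\varphi$ and $0<y\le1$,
\[
\int_0^1|\varphi(s+iy)|^{-1/2}\,ds
\le C\bigl(\max_{\mathcal D}|\varphi|\bigr)^{-1/2}.
\]
For polynomials this is clear. In the other case, rotate so that
$\re\varphi\ge0$. Then $\re(\varphi^{-1/2})$ is a positive harmonic
function comparable to $|\varphi|^{-1/2}$. By the Poisson formula, its
integral is at most a constant times its value at $i+iy$, and Harnack's
inequality finishes the estimate. By H\"older's inequality,
(\ref{eq:claim}) therefore holds for any product of at most four
elementary functions. Since $1/(f+i)$ is elementary, it remains to write
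$P$ as a product of at most three.

If $p_1=0$, then $P=-p_2$. Otherwise put $M=p_2/p_1$, so that
$\im M=\Delta(v)\im z/|p_1|^2$. If $\Delta(v)\le0$, then $P=p_1(f-M)$ and
$f-M$ takes values in $\HH$.

If $\Delta(v)>0$, then $M$ is an automorphism of $\HH$. By approximation
and Fatou's lemma, we may assume that $f$ has relatively compact image.
Then $M^{-1}\circ f$ has a fixed point $z_0$. Put $a=f(z_0)=M(z_0)$. By
the Schwarz lemma,
\[
\frac{f-a}{f-\bar a}=\frac{M-a}{M-\bar a}\,\varphi,\qquad |\varphi|<1,
\]
with $\varphi$ holomorphic. Rearranging gives
\[
P=\frac{(p_2-ap_1)(f-\bar a)(1-\varphi)}{\bar a-a},
\]
which is a product of three elementary functions. \qed

\head{Proof of Lemma~\ref{lem:proj}.}
Let $N_\delta$ denote the covering number by balls of radius $\delta$. We
use the theorem of Bourgain \cite{Bo} in the form of
\cite[Theorem 1]{He}. Given $0<\beta<4$ and $\kappa>0$, there is
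$\eps_0>0$ such that the following holds for small $\delta$. Let $A$ be a
subset of the unit ball of $\R^4$ with
$N_\delta(A)\ge\delta^{-\beta+\eps_0}$, and let $\psi$ be a random unit
covector. Suppose that for all $r\ge\delta$, all $z$ and all unit $e$,
\[
N_\delta(A\cap\Ball(z,r))\le\delta^{-\eps_0}r^\kappa N_\delta(A),\qquad
\Pr(|\psi(e)|\le r)\le\delta^{-\eps_0}r^\kappa .
\]
Then with probability at least $1-\delta^{\eps_0}$, every $A'\subset A$
with $N_\delta(A')\ge\delta^{\eps_0}N_\delta(A)$ satisfies
$N_\delta(\psi(A'))\ge\delta^{-\beta/4-\eps_0}$.

Take $\kappa=\min(\beta,1/8)$ and $\eps=\eps_0/5$. We may assume that
$\vartheta(A)\ge\delta^\eps$. By the definition of $A$, every
$A'\subset A$ with $\vartheta(A')\ge\delta^\eps$, and every $r\ge\delta$,
satisfy
\[
N_\delta(A')\ge C^{-1}\delta^{-\beta+2\eps},\qquad
N_\delta(A\cap\Ball(z,r))\le C\delta^{-\beta-2\eps}r^\beta .
\]
So the theorem applies to $A$, and every such $A'$ has
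$N_\delta(A')\ge\delta^{\eps_0}N_\delta(A)$. Given $\psi$, let $A'$ be the
set of $w\in A$ with
$\vartheta\{w':|\psi(w'-w)|\le\delta\}\ge\delta^{\beta/4+\eps}$. Then
$N_\delta(\psi(A'))\le C\delta^{-\beta/4-\eps}$. Hence
$\vartheta(A')<\delta^\eps$, except for a set of $\psi$ of probability at
most $\delta^{\eps_0}$. \qed

\begin{thebibliography}{EMaMo}

\bibitem[AGY]{AGY} A.~Avila, S.~Gou\"ezel, J.-C.~Yoccoz, Exponential
mixing for the Teichm\"uller flow, {\em Publ. Math. IH\'ES} {\bf 104}
(2006), 143--211.

\bibitem[Ba1]{Ba1} M.~Bainbridge, Euler characteristics of Teichm\"uller
curves in genus two, {\em Geom. Topol.} {\bf 11} (2007), 1887--2073.

\bibitem[Ba2]{Ba2} M.~Bainbridge, Billiards in L-shaped tables with
barriers, {\em Geom. Funct. Anal.} {\bf 20} (2010), 299--356.

\bibitem[BSW]{BSW} M.~Bainbridge, J.~Smillie, B.~Weiss, Horocycle
dynamics: new invariants and eigenform loci in the stratum $\cH(1,1)$,
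{\em Mem. Amer. Math. Soc.} {\bf 280} (2022).

\bibitem[BH]{BH} T.~B\'enard, W.~He, Multislicing and effective
equidistribution for random walks on some homogeneous spaces, preprint
(2024).

\bibitem[BEW]{BEW} C.~Bonatti, A.~Eskin, A.~Wilkinson, Projective
cocycles over $SL(2,\R)$ actions: measures invariant under the upper
triangular group, {\em Ast\'erisque} {\bf 415} (2020), 157--180.

\bibitem[Bo]{Bo} J.~Bourgain, The discretized sum-product and projection
theorems, {\em J. Anal. Math.} {\bf 112} (2010), 193--236.

\bibitem[BFLM]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss, S.~Mozes,
Stationary measures and equidistribution for orbits of nonabelian
semigroups on the torus, {\em J. Amer. Math. Soc.} {\bf 24} (2011),
231--280.

\bibitem[CK]{CK} J.~Chaika, O.~Khalil, Veech surfaces and expanding twist
tori on moduli spaces of Abelian differentials, arXiv:2507.09775.

\bibitem[CWY]{CWY} J.~Chaika, B.~Weiss, F.~Ygouf, Horocycle dynamics in
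rank one invariant subvarieties I: weak measure classification and
equidistribution, arXiv:2301.12419.

\bibitem[EFW]{EFW} A.~Eskin, S.~Filip, A.~Wright, The algebraic hull of
the Kontsevich--Zorich cocycle, {\em Ann. of Math.} {\bf 188} (2018),
281--313.

\bibitem[EMaMo]{EMaMo} A.~Eskin, J.~Marklof, D.~Witte Morris, Unipotent
flows on the space of branched covers of Veech surfaces, {\em Ergodic
Theory Dynam. Systems} {\bf 26} (2006), 129--162.

\bibitem[EMa]{EMa} A.~Eskin, H.~Masur, Asymptotic formulas on flat
surfaces, {\em Ergodic Theory Dynam. Systems} {\bf 21} (2001), 443--478.

\bibitem[EMS]{EMS} A.~Eskin, H.~Masur, M.~Schmoll, Billiards in rectangles
with barriers, {\em Duke Math. J.} {\bf 118} (2003), 427--463;
arXiv:math/0107204.

\bibitem[EMZ]{EMZ} A.~Eskin, H.~Masur, A.~Zorich, Moduli spaces of Abelian
differentials: the principal boundary, counting problems, and the
Siegel--Veech constants, {\em Publ. Math. IH\'ES} {\bf 97} (2003),
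61--179.

\bibitem[EMi]{EMi} A.~Eskin, M.~Mirzakhani, Invariant and stationary
measures for the $SL(2,\R)$ action on moduli space, {\em Publ. Math.
IH\'ES} {\bf 127} (2018), 95--324.

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, Isolation,
equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli
space, {\em Ann. of Math.} {\bf 182} (2015), 673--721.

\bibitem[Fo1]{Fo1} G.~Forni, Deviation of ergodic averages for
area-preserving flows on surfaces of higher genus, {\em Ann. of Math.}
{\bf 155} (2002), 1--103.

\bibitem[Fo2]{Fo2} G.~Forni, Limits of geodesic push-forwards of horocycle
invariant measures, arXiv:1908.11037.

\bibitem[He]{He} W.~He, Orthogonal projections of discretized sets,
{\em J. Fractal Geom.} {\bf 7} (2020), 271--317.

\bibitem[LMW]{LMW} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang, Effective
equidistribution for some one parameter unipotent flows, preprint (2022).

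\bibitem[Ma1]{Ma1} H.~Masur, Lower bounds for the number of saddle
connections and closed trajectories of a quadratic differential, in
{\em Holomorphic functions and moduli I}, Springer, 1988, 215--228.

\bibitem[Ma2]{Ma2} H.~Masur, The growth rate of trajectories of a
quadratic differential, {\em Ergodic Theory Dynam. Systems} {\bf 10}
(1990), 151--176.

\bibitem[Mc1]{Mc1} C.~McMullen, Billiards and Teichm\"uller curves on
Hilbert modular surfaces, {\em J. Amer. Math. Soc.} {\bf 16} (2003),
857--885.

\bibitem[Mc2]{Mc2} C.~McMullen, Dynamics of $SL_2(\R)$ over moduli space
in genus two, {\em Ann. of Math.} {\bf 165} (2007), 397--456.

\bibitem[Ra]{Ra} J.~Rached, Separation of horocycle orbits on moduli space
in genus 2, arXiv:2406.19527.

\bibitem[Sa]{Sa} A.~Sanchez, Effective equidistribution of large
dimensional measures on affine invariant submanifolds, arXiv:2306.06740.

\bibitem[Ve]{Ve} W.~Veech, Teichm\"uller curves in moduli space,
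Eisenstein series and an application to triangular billiards,
{\em Invent. Math.} {\bf 97} (1989), 553--583.

\end{thebibliography}
\end{document}
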